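\documentclass[10pt,reqno]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{innerthm}{Theorem}
\newenvironment{customthm}[1]{\renewcommand\theinnerthm{#1}\innerthm}{\endinnerthm}
\newtheorem{innercor}{Corollary}
\newenvironment{customcor}[1]{\renewcommand\theinnercor{#1}\innercor}{\endinnercor}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label=$(\roman*)$}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\fa}{\mathfrak{a}}
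\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\red}{\mathrm{red}}

\begin{document}
\title[Regular alterations over Henselian rings and Tate algebras]{Regular alterations over\\ excellent Henselian rings and Tate algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In mixed characteristic, de Jong's theorem on alterations is available over quasi-excellent bases of dimension at most three. Over other bases one has to use Gabber's weak local uniformization, which gives up properness. We prove that every integral separated scheme of finite type over an excellent Henselian local ring of residue characteristic $p$ has a regular projective alteration whose degree is a power of $p$. There is no restriction on the dimension or on the residue field. In particular, complete local domains of mixed characteristic have regular alterations, and every reduced quasi-excellent scheme has them locally in the Nisnevich topology. The same holds over Tate algebras with coefficients in a complete discrete valuation ring of mixed characteristic, and this gives log smooth altered models of possibly singular affinoid spaces.
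\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
An \textsl{alteration} is a proper, surjective, generically finite morphism of integral Noetherian schemes. It is \textsl{regular} if its source is regular. De Jong proved that varieties, and schemes of finite type over a complete discrete valuation ring, have regular alterations \cite{dJ96}. This theorem replaces resolution of singularities in much of positive and mixed characteristic geometry.

\par One would like to have it for all excellent rings. However, theorems about varieties do not always survive at that level of generality. Datta and Murayama found excellent regular rings of prime characteristic with no nonzero $p^{-1}$-linear maps \cite{DM23}, something that cannot happen for rings of finite type over a field or for complete local rings. Their examples are Tate algebras and Henselian rings of convergent power series. In this paper we consider Henselian rings and Tate algebras from the point of view of the following question (cf.\ \cite{dJ97}, \cite[Exp.\ X]{ILO14}, \cite{Tem17a}).

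\begin{question}\label{ques:main}
Does every integral quasi-excellent scheme $X$ have a regular alteration? Can its degree be chosen to be divisible only by primes that are not invertible on $X$?
\end{question}

\noindent Our main result answers both parts over every excellent Henselian local ring. We fix a prime $p$, and call an alteration a \textsl{$p$-alteration} if its degree is a power of $p$.

\begin{customthm}{A}
Let $R$ be a quasi-excellent ring satisfying one of the following conditions:
\begin{enumerate}
\item $R$ is Henselian local, with residue field of characteristic $p$.
\item $R$ is Henselian along $pR$, and $(R/pR)_\red$ is of finite type over a field.
\end{enumerate}
Let $X$ be an integral separated scheme of finite type over $R$, and let $Z \subsetneq X$ be closed. Then there is a projective $p$-alteration $f\colon Y \to X$ such that $Y$ is regular and $f^{-1}(Z)$ is the support of a simple normal crossings divisor.
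\end{customthm}

Case $(i)$ contains all complete local rings of residue characteristic $p$, as well as the Henselian examples of \cite{DM23}. Case $(ii)$ contains the Tate algebras $V\{t_1,\dots,t_n\}$ over a complete discrete valuation ring $V$ of mixed characteristic.

\par We compare Theorem A with earlier work. In characteristic zero, Question \ref{ques:main} is settled by resolution of singularities \cite{Tem08}. De Jong treated schemes of finite type over an excellent base of dimension at most two \cite{dJ97}. Gabber showed how to make the degree prime to a given invertible prime $\ell$ \cite[Exp.\ X]{ILO14}. Temkin obtained $p$-alterations over any base whose own alterations can be resolved in this way \cite{Tem17a}, and the theorem of Cossart and Piltant \cite{CP19} supplies such bases in dimension at most three. To our knowledge, the existence of a regular alteration of any degree was not known for a complete local domain of mixed characteristic and dimension at least four.

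\par For a general quasi-excellent scheme, the standard substitute is Gabber's weak local uniformization theorem \cite[Exp.\ VII, IX]{ILO14}; see \cite{Mur22} for an application in commutative algebra. It produces finitely many regular schemes that cover $X$ in the alteration topology. These schemes need not be proper over an \'etale neighborhood in $X$, and the control on degrees is for one prime $\ell$ at a time. Theorem A removes both restrictions.

\begin{customcor}{B}
Let $X$ be a reduced quasi-excellent scheme, $Z \subseteq X$ a nowhere dense closed subset, and $x \in X$. There is an \'etale neighborhood $(U,u) \to (X,x)$ with $\kappa(u) = \kappa(x)$ such that each irreducible component of $U$ has a regular projective alteration on which the preimage of $Z$ is the support of a simple normal crossings divisor, and whose degree is a power of the characteristic exponent of $\kappa(x)$.
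\end{customcor}

\par For Tate algebras our argument gives more than regularity.

\begin{customthm}{C}
Let $K$ be a complete discretely valued field of characteristic zero and residue characteristic $p$. Let $\mathcal{A}$ be a $K$-affinoid domain, and let $\mathfrak{X}$ be an admissible formal model of $\Sp \mathcal{A}$. Then there are a finite extension $K'/K$ and a proper morphism $\mathfrak{Y} \to \mathfrak{X}$ such that:
\begin{itemize}
\item $\mathfrak{Y}$ is a regular formal scheme over $K'^\circ$, and is log smooth over $K'^\circ$ with respect to a simple normal crossings divisor.
\item The generic fiber of $\mathfrak{Y} \to \mathfrak{X}$ is the analytification of a $p$-alteration of $\Spec \mathcal{A}$.
\end{itemize}
\end{customthm}

\noindent When $\mathcal{A}$ is smooth, this can be deduced from Elkik's algebraization theorem \cite{Elk73} and \cite{Tem17a}. The theorems of Hartl \cite{Har03} and Temkin \cite{Tem17b} give semistable models of smooth spaces after an \'etale covering. Theorem C allows arbitrary singularities and involves no localization.

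\par We also record two consequences in commutative algebra. The first is a local form, for alterations, of Grothendieck's conjectural characterization of quasi-excellence by resolution of singularities. The second extends the regularity criterion of Ma and Schwede \cite{MS20} to mixed characteristic.

\begin{customcor}{D}
Let $R$ be a Noetherian Henselian local ring.
\begin{enumerate}
\item $R$ is quasi-excellent if and only if every module-finite $R$-algebra that is a domain has a regular alteration.
\item Suppose $R$ is an excellent domain of mixed characteristic. Then $R$ is regular if and only if $\mathbf{R}\Gamma(Y,\cO_Y)$ has finite projective dimension for every regular alteration $Y \to \Spec R$.
\end{enumerate}
\end{customcor}

\par Our starting point is Gabber's partial algebraization \cite[Exp.\ IV, V]{ILO14}. Using theorems of Epp, Weierstrass and Elkik, Gabber shows that a suitable finite extension of a complete local domain is the completion of a relative curve over a complete local ring of smaller dimension. We strengthen this in three ways in Section \ref{sec:algebraization}. We algebraize an arbitrary blowup together with the ring, so that the induction never has to localize on an alteration. We use only a finite extension of $p$-power degree, by means of Pank's theorem, whose relevance to alterations was discovered by Temkin. Finally, we choose the base of the curve so that its alterations do not split after completion, which is what preserves the degree. Temkin's theorem on relative curves then completes the induction.

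\par We do not remove the Henselian hypothesis. In particular, we do not answer Question \ref{ques:main} for a general excellent local domain of mixed characteristic.

\subsection*{Organization of the paper}
Section \ref{sec:review} states the results that we use. In Section \ref{sec:algebraization} we prove the algebraization theorem. In Section \ref{sec:complete} we apply it to complete local rings and Tate algebras, and prove Theorem C. In Section \ref{sec:henselian} we pass to Henselian rings, and prove Theorem A and its corollaries.

\subsection*{Notation}
We write $K(X)$ for the function field of an integral scheme $X$, and $K(A)$ for the fraction field of a domain $A$. We abbreviate ``simple normal crossings'' to \textsl{snc}; the empty divisor is snc. A morphism is \textsl{regular} if it is flat with geometrically regular fibers. The pullback of a regular scheme with an snc divisor along a regular morphism is again such a pair. If $V$ is a complete discrete valuation ring of mixed characteristic, $V\{t_1,\dots,t_n\}$ is the $p$-adic completion of $V[t_1,\dots,t_n]$. It is excellent \cite{Val76}.

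\section{A review of alterations and approximation}\label{sec:review}

\subsection{Resolvable schemes}
\begin{definition}
Let $X$ be an integral Noetherian scheme and let $Z \subsetneq X$ be closed. A \textsl{$p$-resolution} of $(X,Z)$ is a projective $p$-alteration $f\colon Y \to X$ such that $Y$ is regular and $f^{-1}(Z)$ is the support of an snc divisor.

An integral quasi-excellent scheme $S$ over $\ZZ_{(p)}$ is \textsl{$p$-resolvable} if $(X,Z)$ has a $p$-resolution for every alteration $X \to S$ and every closed $Z \subsetneq X$.
\end{definition}

\noindent Such schemes are called universally $\{p\}$-resolvable in \cite{Tem17a}. An alteration of a $p$-resolvable scheme is $p$-resolvable.

\begin{remark}\label{rem:reductions}
\leavevmode
\begin{enumerate}
\item If $Z$ is the support of a Cartier divisor, it is enough that $f^{-1}(Z)$ be contained in an snc divisor, because it is then a union of components of that divisor.
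\item Let $R$ be a quasi-excellent domain, $X \to \Spec R$ an alteration, and $A$ the normalization of $R$ in $K(X)$. By Chow's lemma, blowing up $Z$, and normalizing, we find a projective birational morphism $X_1 \to X$ such that $X_1$ is projective over $A$ and the preimage of $Z$ supports a Cartier divisor. Since $X_1 \to \Spec A$ is projective and birational, it is a blowup. Thus, to show that $\Spec R$ is $p$-resolvable, we may assume that $X$ is a blowup of such a ring $A$ and that $Z$ supports a Cartier divisor.
\end{enumerate}
\end{remark}

\begin{theorem}[Temkin]\label{thm:temkin}
Let $S$ be $p$-resolvable. Let $X$ be an integral separated scheme of finite type over $S$ that dominates $S$, and let $Z \subsetneq X$ be a reduced closed subscheme.
\begin{enumerate}
\item The pair $(X,Z)$ has a $p$-resolution.
\item Suppose that the generic fiber of $X \to S$ is a smooth geometrically connected curve, and that the generic fiber of $Z$ is \'etale over $K(S)$. Then there are a projective $p$-alteration $S' \to S$, a projective birational morphism from an integral scheme $X'$ onto the closure of the generic fiber in $X \times_S S'$, and snc divisors $W' \subseteq S'$ and $D' \subseteq X'$ with the following properties. The schemes $S'$ and $X'$ are regular, $D'$ is the union of the preimages of $Z$ and $W'$, and $(X',D') \to (S',W')$ is log smooth.
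\end{enumerate}
\end{theorem}

\begin{proof}[Indication of proof]
These are \cite[Thms.\ 4.3.1 and 4.2.1]{Tem17a}, which refine \cite[Exp.\ X, Thms.\ 3.5 and 3.4]{ILO14}.
\end{proof}

\subsection{Ramification and approximation}
For a field $k$ of characteristic $p$, we write $k^{p^\infty} = \bigcap_n k^{p^n}$ for its largest perfect subfield.

\begin{theorem}\label{thm:tools}
\leavevmode
\begin{enumerate}
\item \textup{(Cohen--Gabber)} A reduced equidimensional complete local ring of characteristic $p$ has a coefficient field $k$ and a system of parameters $t_1,\dots,t_n$ such that it is finite and generically \'etale over $k[[t_1,\dots,t_n]]$.
\item \textup{(Epp)} Let $V \subseteq V'$ be an extension of discrete valuation rings with residue fields $k \subseteq k'$ of characteristic $p$. Suppose that $V$ is complete and $k'^{p^\infty}$ is separable algebraic over $k$. Then there is a finite extension $V_1$ of $V$ such that the normalization of $(V' \otimes_V V_1)_\red$ has ramification index $1$ over $V_1$ at all its maximal ideals.
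\item \textup{(Pank)} Let $K$ be a complete discretely valued field with perfect residue field of characteristic $p$, and let $K_1/K$ be finite. Then there is a totally ramified extension $K_2/K$ of $p$-power degree such that $K_1K_2/K_2$ is tamely ramified.
\item \textup{(Elkik)} Let $(B,gB)$ be a Noetherian Henselian pair, where $g$ is a nonzerodivisor, and let $\widehat{B}$ be the $g$-adic completion. Base change is an equivalence between finite \'etale $B[1/g]$-algebras and finite \'etale $\widehat{B}[1/g]$-algebras.
\item \textup{(Popescu)} Let $(B,I)$ be a Noetherian Henselian pair such that the map to the $I$-adic completion $\widehat{B}$ is regular. For every finite type $B$-algebra $B_1$, every $B$-algebra map $B_1 \to \widehat{B}$, and every $n$, there is a $B$-algebra map $B_1 \to B$ that agrees with the given one modulo $I^n$.
\end{enumerate}
\end{theorem}

\begin{proof}[Indication of proof]
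For $(i)$ see \cite[Exp.\ IV, Thm.\ 2.1.1]{ILO14}, and for $(ii)$ see \cite{Epp73} or \cite[Tag 09F9]{Stacks}. Pank's theorem \cite[Thm.\ 2.1]{KPR86} says that the algebraic closure of $K$ is the compositum of the maximal tame extension and a maximal purely wild extension. This gives $(iii)$; see also \cite[\S2]{Tem17a}. For $(iv)$ see \cite{Elk73} and \cite[Prop.\ 5.4.53]{GR03}, and for $(v)$ see \cite[Tag 0AH5]{Stacks}.
\end{proof}

\section{Algebraization of blowups}\label{sec:algebraization}
The following notion describes what the induction needs.

\begin{definition}\label{def:model}
Let $X \to S$ be a dominant morphism of integral Noetherian schemes, and let $Z \subsetneq X$ be closed. A \textsl{curve model} of $(X,Z)$ over $S$ consists of an integral separated $S$-scheme $X_0$ of finite type, a closed subset $Z_0 \subsetneq X_0$, and a regular $S$-morphism $X \to X_0$, such that:
\begin{itemize}
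\item the generic fiber of $X_0 \to S$ has dimension one;
\item $Z$ is contained in the preimage of $Z_0$; and
\item $K(S)$ is algebraically closed in $K(X)$.
\end{itemize}
\end{definition}

\par We first find a Noether normalization that is tame along the special fiber. Here \textsl{tame} means that the ramification indices are prime to $p$ and the residue field extensions are separable. This is a variant of the structure theorem in \cite[Exp.\ IV, \S4]{ILO14}.

\begin{lemma}\label{lem:tame}
Let $A$ be a complete normal local domain of mixed characteristic $(0,p)$ and dimension $d \ge 2$. There are a finite extension of normal domains $A \subseteq \widetilde{A}$ of $p$-power degree, a complete discrete valuation ring $V$ with uniformizer $\pi$, and a finite injection $V[[t_1,\dots,t_{d-1}]] \to \widetilde{A}$ that is tame over the prime $(\pi)$.
\end{lemma}

\begin{proof}
Let $k$ be the residue field of $A$, and put $k_0 = k^{p^\infty}$. There is a unique local map from the ring of Witt vectors $W(k_0)$ to $A$ that induces the inclusion $k_0 \subseteq k$. Let $V_0$ be the integral closure of $W(k_0)$ in $A$, and let $K_0 = K(V_0)$. A finite extension of $W(k_0)$ inside $A$ has a perfect residue field contained in $k$, and so it is totally ramified. Its ramification index is at most the valuation of $p$ at any height one prime of $A$ containing $p$. Hence $V_0$ is a finite totally ramified extension of $W(k_0)$. Since $A$ is normal, $K_0$ is algebraically closed in $K(A)$.

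\par Let $\fp$ be a minimal prime of $pA$. We claim that $\kappa(\fp)^{p^\infty}$ is algebraic over $k_0$. A nonzero element of this field has valuation zero at every height one prime of the normalization of $A/\fp$. Thus $\kappa(\fp)^{p^\infty}$ is a subfield of that normalization, and it embeds into $k'^{p^\infty}$, where $k'$ is the residue field of the normalization. The extension $k'/k$ is finite. So for every large power $q$ of $p$, an element $x \in k'^{p^\infty}$ is the $q$-th power of an element separable over $k$, and the minimal polynomial of $x$ over $k$ has coefficients in $k^q$. These coefficients therefore lie in $k_0$, which proves the claim.

\par We can now apply Theorem \ref{thm:tools}$(ii)$ to each of the extensions $V_0 \subseteq A_\fp$. Because $k_0$ is perfect, its conclusion persists under further finite extensions. Hence one finite extension $K_1/K_0$ works for all $\fp$. Choose $K_2/K_0$ as in Theorem \ref{thm:tools}$(iii)$, with valuation ring $V_2$ and uniformizer $\pi$. The ring $K(A) \otimes_{K_0} K_2$ is a field of $p$-power degree over $K(A)$. Let $\widetilde{A}$ be the normalization of $A$ in it. The ramification indices of $\widetilde{A}$ over $V_2$ at the minimal primes of $\pi$ become $1$ after base change to $K_1K_2$. They therefore divide the ramification index of $K_1K_2/K_2$, which is prime to $p$.

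\par The ring $(\widetilde{A}/\pi\widetilde{A})_\red$ is equidimensional of dimension $d-1$. By Theorem \ref{thm:tools}$(i)$, it is finite and generically \'etale over $\widetilde{k}[[t_1,\dots,t_{d-1}]]$ for some coefficient field $\widetilde{k}$. Lift this coefficient field to a map $C \to \widetilde{A}$ from a Cohen ring, and lift the $t_i$ arbitrarily. By uniqueness, the map from $C$ restricts to the given map on $W(k_0)$. Since $V_2$ is totally ramified over $W(k_0)$, the ring $V = C \otimes_{W(k_0)} V_2$ is a complete discrete valuation ring with uniformizer $\pi$. The resulting map $V[[t_1,\dots,t_{d-1}]] \to \widetilde{A}$ is finite, is injective for dimension reasons, and is tame over $(\pi)$ by construction.
\end{proof}

\par We now come to the algebraization theorem. Let $n \ge 1$. We consider three situations, in each of which $A$ is a normal domain that is finite and generically \'etale over a subring $O$.
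\begin{itemize}
\item[(E)] $V$ is a field of characteristic $p$ and $O = V[[t_1,\dots,t_n]]$. Here we put $\pi = 1$.
\item[(M)] $V$ is a complete discrete valuation ring of mixed characteristic $(0,p)$ with uniformizer $\pi$, we have $O = V[[t_1,\dots,t_n]]$, and $A$ is tame over $(\pi)$.
\item[(T)] $V$ and $\pi$ are as in (M), and $O = V\{t_1,\dots,t_n\}$.
\end{itemize}

\begin{theorem}\label{thm:algebraization}
In each of these situations, let $X$ be a blowup of $\Spec A$ and let $Z \subsetneq X$ be closed. Then $(X,Z)$ has a curve model $(X_0,Z_0)$ over $\Spec A'$, where $A' \subseteq A$ is a normal domain that is finite over a subring of the same form as $O$ in $n-1$ variables.

In situation \textup{(T)}, we can arrange that $Z_0 \supseteq V(\pi)$ and that $X \to X_0$ is an open immersion modulo every power of $\pi$.
\end{theorem}

\begin{proof}
\textit{Step 1: the choice of a polynomial.}
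Write $X$ as the blowup of a nonzero ideal $\fa \subseteq A$. The blowup does not change if we multiply $\fa$ by a nonzero element of $K(A)$. The semilocalization of $A$ at the minimal primes of $\pi$ is a principal ideal domain. So in situation (M) we may assume that $\fa$ lies in none of these primes, and then $\fa \cap O \not\subseteq \pi O$.

\par There is now a nonzero $f \in O$, which in (M) and (T) is not divisible by $\pi$, with the following properties:
\begin{itemize}
\item $A[1/\pi f]$ is \'etale over $O[1/\pi f]$;
\item $Z$ lies over $V(\pi f)$; and
\item $\fa$ contains a power of $g$, where $g = f$ in (E) and (M), and $g = \pi f$ in (T).
\end{itemize}
Make a change of variables $t_i \mapsto t_i + t_n^{a_i}$ for $i < n$, and multiply $f$ by $t = t_n$. Let $O' \subseteq O$ be the subring of series in $t_1,\dots,t_{n-1}$. For suitable $a_i$, the Weierstrass preparation theorem allows us to assume that $f \in O'[t]$ is monic of positive degree, and is a distinguished polynomial in (E) and (M).

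\par By Weierstrass division, $O'[t]/(f^m) \to O/(f^m)$ is an isomorphism for all $m$. In (T) the same is true with $\pi^m$ in place of $f^m$. The exact sequence
\[
0 \longrightarrow O'[t]/(\pi^m) \xrightarrow{\ f^m\ } O'[t]/(g^m) \longrightarrow O'[t]/(f^m) \longrightarrow 0
\]
and its analogue for $O$ then show that it is true for $g^m$. Thus, in all three situations, $O$ is the $g$-adic completion of $O'[t]$.

\par Let $B$ be the Henselization of $O'[t]$ along $g$. It is a Noetherian normal ring with $g$-adic completion $O$. Since $O'[t]$ is excellent and $B$ is ind-\'etale over it, the map $B \to O$ is regular. It is also faithfully flat, so $B$ is a subring of $O$.

\medskip\noindent\textit{Step 2: descent of $A$.}
We claim that there is a finite $B$-algebra $A^h$ with $A^h \otimes_B O \cong A$.

\par In (E) and (T), the algebra $A[1/g]$ is finite \'etale over $O[1/g]$. By Theorem \ref{thm:tools}$(iv)$ it descends to a finite \'etale $B[1/g]$-algebra. Let $A^h$ be the normalization of $B$ in this algebra; it is finite over $B$. As $B \to O$ is regular, $A^h \otimes_B O$ is normal. It is also finite over $O$, has no $g$-torsion, and agrees with $A$ after inverting $g$. Hence it equals $A$.

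\par In (M), let $e$ be the product of the ramification indices of $A$ over $(\pi)$. Let $V_1$ be the normalization of $V$ in the splitting field of $T^e - \pi$, and let $\Gamma$ be the Galois group. Put $O_1 = O \otimes_V V_1$ and $B_1 = B \otimes_V V_1$, and let $A_1$ be the normalization of $A \otimes_V V_1$. Then $A_1^\Gamma = A$. By Abhyankar's lemma, $A_1$ is \'etale over the regular ring $O_1 = V_1[[t_1,\dots,t_n]]$ at the height one prime containing $\pi$. It is therefore \'etale over $O_1[1/g]$, by purity of the branch locus.

\par The pair $(B_1,gB_1)$ is Henselian with completion $O_1$. So the argument used for (E) and (T) gives a finite $B_1$-algebra $A_1^h$ with $A_1^h \otimes_B O = A_1$. Since the functor in Theorem \ref{thm:tools}$(iv)$ is fully faithful, the semilinear action of $\Gamma$ descends to $A_1^h$. Taking invariants commutes with flat base change, so $A^h = (A_1^h)^\Gamma$ has the required property.

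\par In all situations, $A^h$ is a subring of $A$. The pair $(A^h,gA^h)$ is Henselian, its completion is $A$, and $A^h \to A$ is regular. Since $A^h/g^mA^h = A/g^mA$ and $\fa$ contains a power of $g$, the ideal $\fa^h = \fa \cap A^h$ satisfies $\fa^hA = \fa$.

\medskip\noindent\textit{Step 3: the base of the curve.}
Let $A'$ be the integral closure of $O'$ in $A$. Since $A$ is normal, $K(A')$ is the algebraic closure of $K(O')$ in $K(A)$. We claim that $A'$ is finite over $O'$ and is contained in $A^h$.

\par Let $L$ be a finite extension of $K(O')$, and let $O'_L$ be the normalization of $O'$ in $L$, which is a finite $O'$-algebra. The ring $O'_L \otimes_{O'} O$ embeds into $O'_L[[t]]$, so it is a domain. Hence $L \otimes_{K(O')} K(O)$ is a field. If $L \subseteq K(A)$, it follows that $[L : K(O')] \le [K(A) : K(O)]$. Thus $A'$ is finite over $O'$.

\par An element $a \in A'$ is a root of a monic polynomial over $A^h$. By Theorem \ref{thm:tools}$(v)$, it is a $g$-adic limit of roots of this polynomial that lie in $A^h$. The polynomial has only finitely many roots in the domain $A$, so $a \in A^h$.

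\medskip\noindent\textit{Step 4: descent to finite type.}
The ring $B$ is a filtered union of domains $B_\lambda$ that are \'etale over $O'[t]$. For large $\lambda$, there is a finite $B_\lambda$-subalgebra $A_\lambda \subseteq A^h$ with $A_\lambda \otimes_{B_\lambda} B = A^h$ that contains $A'$ and a finite set of generators of $\fa^h$. Let $X_0$ be the blowup of $\Spec A_\lambda$ along the ideal generated by these elements, and let $Z_0 = V(\pi f) \subseteq X_0$.

\par The map $B_\lambda \to O$ is regular. Since blowing up commutes with flat base change, we have
\[
X = X_0 \times_{\Spec B_\lambda} \Spec O .
\]
Hence $X \to X_0$ is regular. The scheme $X_0$ is of finite type over $A'$, and $K(X_0)$ is finite over $K(O')(t)$. So $(X_0,Z_0)$ is a curve model over $\Spec A'$.

\par Finally, in (T) the map $B_\lambda/(\pi^m) \to O/(\pi^m) = O'[t]/(\pi^m)$ defines a section of an \'etale morphism, and hence an open immersion.
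\end{proof}

\section{Complete local rings and Tate algebras}\label{sec:complete}
A general alteration of a curve model may split into several components after pullback, and then we lose control of the degree. The next lemma shows that this does not happen for alterations that come from the base.

\begin{lemma}\label{lem:pullback}
Let $(X_0,Z_0)$ be a curve model of $(X,Z)$ over $S$. Let $Y_0 \to X_0$ be a projective alteration such that $K(Y_0)$ is generated by $K(X_0)$ and an extension $L/K(S)$ of $p$-power degree. Suppose that $Y_0$ is regular and that the preimage of $Z_0$ is contained in an snc divisor $D_0$.

Then $Y = X \times_{X_0} Y_0$ is a regular projective $p$-alteration of $X$, and the preimage of $D_0$ is an snc divisor containing the preimage of $Z$.
\end{lemma}

\begin{proof}
The morphism $Y \to Y_0$ is regular, so $Y$ is regular and the preimage of $D_0$ is snc. By flatness, every generic point of $Y$ lies over the generic point of $X_0$. Over a neighborhood of that point, $Y \to X$ is finite and flat. Hence the generic points of $Y$ lie over the generic point of $X$, and the total ring of fractions of $Y$ is
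\[
K(X) \otimes_{K(X_0)} K(Y_0).
\]
This ring is reduced, and is a nonzero quotient of $K(X) \otimes_{K(S)} L$. Let $L_s$ be the separable closure of $K(S)$ in $L$. Since $K(S)$ is algebraically closed in $K(X)$, the ring $K(X) \otimes_{K(S)} L_s$ is a field, and its degree over $K(X)$ is a power of $p$. As $L/L_s$ is purely inseparable, the total ring of fractions of $Y$ is a purely inseparable field extension of this field. So $Y$ is integral, of $p$-power degree over $X$.
\end{proof}

\begin{theorem}\label{thm:complete}
If $R$ is a complete local domain of residue characteristic $p$, then $\Spec R$ is $p$-resolvable.
\end{theorem}

\begin{proof}
We use induction on $d = \dim R$. For $d \le 1$, normalization suffices. Let $d \ge 2$. By Remark \ref{rem:reductions}$(ii)$, it is enough to treat a pair $(X,Z)$ where $X$ is a blowup of a complete normal local domain $A$ of dimension $d$, and $Z$ supports a Cartier divisor.

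\par If $A$ has characteristic $p$, then Theorem \ref{thm:tools}$(i)$ puts us in situation (E). Otherwise, we replace $A$ by the ring $\widetilde{A}$ of Lemma \ref{lem:tame}, and $X$ by the blowup of the extended ideal. This is a finite $p$-alteration of $X$, and it puts us in situation (M).

\par By Theorem \ref{thm:algebraization}, the pair $(X,Z)$ has a curve model $(X_0,Z_0)$ over $S = \Spec A'$, where $A'$ is a complete local domain of dimension $d-1$. By induction, $S$ is $p$-resolvable. The generic fiber of $X_0 \to S$ is a geometrically irreducible curve. Choose a finite purely inseparable extension $K_1/K(S)$ such that the normalization of the reduced base change of this curve is smooth, and the reduced preimage of $Z_0$ in it is \'etale over $K_1$. Let $S_1$ be the normalization of $S$ in $K_1$, and let $X_1$ be the normalization of $(X_0 \times_S S_1)_\red$.

\par Apply Theorem \ref{thm:temkin}$(ii)$ to $X_1 \to S_1$ and the preimage of $Z_0$. We obtain a $p$-alteration $S' \to S_1$ and a regular projective alteration $Y_0 \to X_0$. The preimage of $Z_0$ is contained in an snc divisor on $Y_0$, and $K(Y_0)$ is generated by $K(X_0)$ and $K(S')$. Lemma \ref{lem:pullback} and Remark \ref{rem:reductions}$(i)$ now give a $p$-resolution of $(X,Z)$.
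\end{proof}

\par For Tate algebras the same induction also keeps track of log smoothness. We give a discrete valuation ring the log structure defined by its closed point.

\begin{proposition}\label{prop:tate}
Let $V$ be a complete discrete valuation ring of mixed characteristic $(0,p)$ with uniformizer $\pi$. Let $X \to \Spec V\{t_1,\dots,t_n\}$ be an alteration, and let $Z \subsetneq X$ be closed. Then there are a finite extension of discrete valuation rings $V \subseteq V'$, a $V'$-scheme $Y$, a regular projective $p$-alteration $Y \to X$ over $V$, and an snc divisor $D \subseteq Y$ such that:
\begin{itemize}
\item $D$ contains the preimage of $Z \cup V(\pi)$; and
\item $(Y,D)$ is log smooth over $V'$ modulo every power of $\pi$.
\end{itemize}
In particular, $X$ is $p$-resolvable.
\end{proposition}

\begin{proof}
The last assertion follows from the others by Remark \ref{rem:reductions}. We use induction on $n$. For $n = 0$, take $Y = \Spec V'$ to be the normalization of $X$.

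\par Let $n \ge 1$. By Remark \ref{rem:reductions}$(ii)$, we may assume that $X$ is a blowup of a normal domain $A$ that is finite over $V\{t_1,\dots,t_n\}$. This is situation (T). Let $(X_0,Z_0)$ be the curve model over $S$ given by Theorem \ref{thm:algebraization}. Then $S$ is an alteration of $\Spec V\{t_1,\dots,t_{n-1}\}$, so it is $p$-resolvable by induction. Since $K(S)$ has characteristic zero, Theorem \ref{thm:temkin}$(ii)$ applies to the normalization of $X_0$ and the preimage of $Z_0$. It gives a log smooth morphism
\[
(X_1,D_1) \longrightarrow (S_1,W_1).
\]
Applying the inductive hypothesis to $(S_1,W_1)$, we obtain a regular projective $p$-alteration $S_2 \to S_1$ and an snc divisor $W_2$ containing the preimage of $W_1$, such that $(S_2,W_2)$ is log smooth over some $V'$ modulo every power of $\pi$.

\par Form the base change of $(X_1,D_1)$ to $(S_2,W_2)$ in the category of fine saturated log schemes. It is finite over the ordinary base change. It is log smooth over $(S_2,W_2)$, hence log regular \cite[Thm.\ 8.2]{Kat94}. Each of its components dominates $S_2$ and its generic fiber is geometrically integral, so it is integral. By \cite{Niz06}, it has a log blowup $(Y_0,D_0)$ with $Y_0$ regular and $D_0$ snc. This pair is still log smooth over $(S_2,W_2)$, and $K(Y_0)$ is generated by $K(X_0)$ and $K(S_2)$.

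\par Let $(Y,D)$ be the pullback of $(Y_0,D_0)$ to $X$. By Lemma \ref{lem:pullback}, $Y$ is a regular projective $p$-alteration of $X$, and $D$ is an snc divisor containing the preimage of $Z \cup V(\pi)$. Modulo any power of $\pi$, the morphism $Y \to Y_0$ is an open immersion. So $(Y,D)$ is log smooth over $V'$ modulo that power.
\end{proof}

\begin{proof}[Proof of Theorem C]
Let $V = K^\circ$. Choose a subring $A_0 \subseteq \mathcal{A}$ that is topologically of finite type over $V$ and satisfies $A_0[1/\pi] = \mathcal{A}$. Lifting a Noether normalization of $A_0/\pi A_0$ makes $A_0$ finite over a subring $V\{t_1,\dots,t_n\}$. By Raynaud's theorem \cite[\S8.4]{Bos14}, some admissible blowup of $\Spf A_0$ admits a morphism of formal models to $\mathfrak{X}$, and such a morphism is proper. This admissible blowup is the $\pi$-adic completion of a blowup $X$ of $\Spec A_0$ with $X_K = \Spec \mathcal{A}$. Apply Proposition \ref{prop:tate} to $X$, and let $\mathfrak{Y}$ be the $\pi$-adic completion of $Y$.
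\end{proof}

\section{Henselian rings}\label{sec:henselian}
It remains to pass from the completion to a Henselian ring. Gabber's method does this by an approximation theorem for schemes of finite type \cite[Exp.\ III]{ILO14}. Because our morphisms are proper, a count of embedding dimensions is enough, and it also preserves the degree.

\begin{proposition}\label{prop:approximation}
Let $(A,I)$ be a Henselian pair, where $A$ is an excellent normal domain whose $I$-adic completion $\widehat{A}$ is an excellent domain. Let $X$ be a blowup of $\Spec A$, and let $Z \subsetneq X$ be the support of a Cartier divisor. If $(X_{\widehat{A}},Z_{\widehat{A}})$ has a $p$-resolution, then $(X,Z)$ has one of the same degree.
\end{proposition}

\begin{proof}
Let $Y' \to X_{\widehat{A}}$ be a $p$-resolution of degree $\delta$. Let $D'_1,\dots,D'_r$ be the components of the preimage of $Z$. Choose a nonzero $h \in \widehat{A}$ such that $Y'$ is finite locally free of rank $\delta$ over $\widehat{A}[1/h]$.

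\par These data descend to a finitely generated $A$-subalgebra $A_1 \subseteq \widehat{A}$ containing $h$. More precisely, there are a projective morphism $Y_1 \to X_{A_1}$ and sections $s_1,\dots,s_r$ of line bundles on $Y_1$ such that:
\begin{itemize}
\item the base change of $Y_1$ to $\widehat{A}$ is $Y'$, and $s_i$ cuts out $D'_i$ there;
\item the preimage of $Z$ in $Y_1$ is contained in $V(s_1 \cdots s_r)$; and
\item $Y_1$ is finite locally free of rank $\delta$ over $A_1[1/h]$.
\end{itemize}
Choose $n \ge 2$ with $h \notin I^n\widehat{A}$. By Theorem \ref{thm:tools}$(v)$, there is an $A$-algebra map $\sigma\colon A_1 \to A$ that agrees with the inclusion modulo $I^n$. Let $Y \to X$ be the base change of $Y_1 \to X_{A_1}$ along $\sigma$, and let $D_i = V(s_i) \subseteq Y$. Since $\sigma(h) \ne 0$, the generic fiber of $Y$ over $A$ is finite of degree $\delta$.

\par The schemes $Y$ and $Y'$ are isomorphic modulo $I^2$, compatibly with the $D_i$ and $D'_i$. Every closed point $y \in Y$ lies over a maximal ideal $\fm$ of $A$, and $\fm \supseteq I$. So $y$ corresponds to a closed point $y' \in Y'$. By the dimension formula, the regular ring $\cO_{Y',y'}$ has dimension $\hgt \fm$. Embedding dimensions at these points depend only on the reductions modulo $I^2$. Hence, for every set $J$ of indices such that $y \in D_i$ for all $i \in J$, we have
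\begin{equation}\label{eq:edim}
\text{the embedding dimension of } \bigcap_{i \in J} D_i \text{ at } y \text{ is } \hgt \fm - |J|.
\end{equation}
For $J = \emptyset$, this is a statement about $Y$ itself.

\par Let $Y^\circ$ be an irreducible component of $Y$ that dominates $\Spec A$, with its reduced structure. It is an alteration of $\Spec A$. So at a closed point $y \in Y^\circ$ over $\fm$, it has dimension $\hgt \fm$, again by the dimension formula. By \eqref{eq:edim} with $J = \emptyset$, the ring $\cO_{Y,y}$ is regular and equals $\cO_{Y^\circ,y}$. It follows that $Y^\circ$ is regular, and is both open and closed in $Y$.

\par Since $Y'$ is connected and proper over $\widehat{A}$, its reduction modulo $I$ is connected. This is also the reduction of $Y$, and every nonempty closed subset of $Y$ meets it. Hence $Y$ is connected, and $Y = Y^\circ$ is a regular alteration of degree $\delta$. Now \eqref{eq:edim} says that $\sum_i D_i$ is an snc divisor. It contains the preimage of $Z$, so we are done by Remark \ref{rem:reductions}$(i)$.
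\end{proof}

\par We can now prove the main theorem, which we restate using the terminology of Section \ref{sec:review}.

\begin{customthm}{A}
Let $R$ be a quasi-excellent ring. Suppose that either
\begin{enumerate}
\item $R$ is Henselian local of residue characteristic $p$; or
\item $R$ is Henselian along $pR$, and $(R/pR)_\red$ is of finite type over a field.
\end{enumerate}
Then $(X,Z)$ has a $p$-resolution for every integral separated $R$-scheme $X$ of finite type and every closed $Z \subsetneq X$.
\end{customthm}

\begin{proof}
Both hypotheses pass to finite $R$-algebras that are domains. So we may assume that $R$ is a domain and that $X$ dominates $\Spec R$. By Theorem \ref{thm:temkin}$(i)$, it suffices to show that $\Spec R$ is $p$-resolvable. By Remark \ref{rem:reductions}$(ii)$, we may then assume that $X$ is a blowup of a normal domain $A$ satisfying $(i)$ or $(ii)$, and that $Z$ supports a Cartier divisor. A normal quasi-excellent domain is excellent.

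\par In case $(i)$, the completion of $A$ is a complete normal local domain. Its spectrum is $p$-resolvable by Theorem \ref{thm:complete}, and Proposition \ref{prop:approximation} applies with $I$ the maximal ideal.

\par In case $(ii)$, let $k$ be a field over which $(A/pA)_\red$ is of finite type. If $p = 0$ in $A$, then $A$ is of finite type over $k$, and we apply Theorem \ref{thm:temkin}$(i)$ with $S = \Spec k$.

\par Otherwise, let $\widehat{A}$ be the $p$-adic completion of $A$. It is normal because $A \to \widehat{A}$ is regular. Its spectrum is connected because $(A,pA)$ is Henselian. So $\widehat{A}$ is a domain. Lift $k \to (A/pA)_\red$ to a map $V \to \widehat{A}$ from a Cohen ring of $k$, and lift a Noether normalization of $(A/pA)_\red$ over $k$. This gives a finite map $V\{t_1,\dots,t_n\} \to \widehat{A}$, which is injective because both rings have dimension $n+1$. Thus $\Spec \widehat{A}$ is $p$-resolvable by Proposition \ref{prop:tate}, and Proposition \ref{prop:approximation} applies with $I = pA$.
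\end{proof}

\begin{remark}
The proof shows that every quotient domain of $R$ has $p$-resolvable spectrum. Hence the whole of \cite[Thm.\ 4.3.1]{Tem17a} applies over $R$. In particular, every dominant morphism of integral separated $R$-schemes of finite type becomes log smooth after $p$-alterations of its source and target.
\end{remark}

\begin{proof}[Proof of Corollary B]
The Henselization of $\cO_{X,x}$ is reduced and quasi-excellent. Each irreducible component of its spectrum has an alteration of the required kind, by Theorem A if $\kappa(x)$ has positive characteristic and by \cite{Tem08} otherwise. The components and their alterations descend to an \'etale neighborhood $(U,u)$ with $\kappa(u) = \kappa(x)$.

\par The descended schemes are regular, and the descended divisors are snc, at all points over $u$, since these properties are unaffected by Henselization. They are open conditions by quasi-excellence. Since the morphisms are proper, they hold everywhere after shrinking $U$.
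\end{proof}

\begin{proof}[Proof of Corollary D]
We first show $(i)$. If $R$ is quasi-excellent, the alterations exist by Theorem A or, in residue characteristic zero, by \cite{Tem08}.

\par For the converse we follow Grothendieck's argument for resolutions. Let $A$ be a finite $R$-algebra that is a domain. It is local. Let $Y \to \Spec A$ be a regular alteration. Then $Y_{\widehat{A}}$ is regular, because its closed points lie on the special fiber, where it has the same completed local rings as $Y$. The ring $K(Y) \otimes_A \widehat{A}$ is therefore regular. It is faithfully flat over $K(A) \otimes_A \widehat{A} = K(A) \otimes_R \widehat{R}$, which is thus regular as well. Every finite extension of the residue field at a prime of $R$ has the form $K(A)$. So the formal fibers of $R$ are geometrically regular, and a local ring with this property is quasi-excellent \cite[Exp.\ I]{ILO14}.

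\par We now show $(ii)$. If $R$ is regular, every bounded complex with finitely generated cohomology has finite projective dimension. For the converse, let $k$ be the residue field of $R$, let $p$ be its characteristic, and let $d = \dim R$. For a regular alteration $Y$, the complex $C_Y = \mathbf{R}\Gamma(Y,\cO_Y)$ is perfect and has no cohomology in negative degrees. By the Auslander--Buchsbaum formula, $\Tor_i^R(k,C_Y) = 0$ for $i > d$.

\par Consider the alterations $Y \to \Spec R$ together with an embedding of $K(Y)$ into a fixed algebraic closure of $K(R)$. Bhatt proved that the filtered colimit of the complexes $C_Y \otimes^{\mathbf{L}}_{\ZZ} \ZZ/p$ is $R^+/pR^+$, where $R^+$ is the absolute integral closure \cite[\S3]{Bha20}. By Theorem A, the regular alterations are cofinal in this system. Hence $\Tor_i^R(k,R^+/pR^+) = 0$ for $i > d+1$.

\par Let $P$ be the $p$-adic completion of $R^+$. Since $p$ annihilates $k$, the module $\Tor_i^R(k,P)$ is a direct summand of $\Tor_i^R(k,P/pP)$, and so it vanishes for $i > d+1$. Finally, $P$ is a perfectoid $R$-algebra with $P \otimes_R k \ne 0$. The existence of such an algebra with $\Tor_i^R(k,P) = 0$ for all large $i$ forces $R$ to be regular, by the theorem of Bhatt, Iyengar and Ma \cite[\S4]{BIM19}.
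\end{proof}

\end{document}
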